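\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sarea}{sarea}
\DeclareMathOperator{\im}{im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Volume-free Cheeger inequalities for coexact 1-forms\\ on rational homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the smallest eigenvalue $\lambda^*$ of the Hodge Laplacian on coexact 1-forms of a hyperbolic rational homology 3-sphere is bounded below in terms of the stable isoperimetric constant $\rho$ alone. Neither the volume nor the injectivity radius enters. The bound has the form $\exp(-\rho^{-1+o(1)})$ as $\rho\to0$, and we construct hyperbolic examples showing that this rate is optimal. For integer homology spheres we obtain a bound that is polynomial in $\rho$.
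\end{abstract}

Cheeger's inequality bounds the spectral gap on functions by an isoperimetric constant, regardless of the size of the manifold. For the smallest eigenvalue $\lambda^*$ of the Hodge Laplacian on coexact 1-forms, the relevant constants were introduced by Lipnowski and Stern \cite{LS} and by Boulanger and Courtois \cite{BC}:
$$\rho(M)=\inf_\gamma\frac{\ell(\gamma)}{\scl(\gamma)},\qquad h_1(M)=\inf_\alpha\frac{\ell(\alpha)}{\sarea(\alpha)}.$$
In the first, $M$ is hyperbolic, $\gamma$ is a rationally nullhomologous closed geodesic, and $\scl$ is stable commutator length. In the second, $\alpha$ is any rationally nullhomologous loop, and $\sarea(\alpha)$ is the infimum of $\operatorname{area}(S)/j$ over surfaces $S$ with boundary $\alpha^j$.

The Cheeger-type inequalities of \cite{LS,BC,Zung,Rudd26} all deteriorate as $M$ grows. The most recent is due to Rudd \cite[Theorem 0.1]{Rudd26}: if $M$ is closed and hyperbolic with $b_1(M)=0$, $\inj(M)>r$ and $\lambda^*<1$, then
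\begin{equation}\label{eq:rudd}
\sqrt{\lambda^*}\ \geq\ \min\Big\{\frac{\rho(M)}{8\pi C_r\sqrt{\vol(M)}},\ \frac1{8C_r^2\vol(M)}\Big\},
\end{equation}
where $C_r$ depends on $r$ and the dimension. As is pointed out in \cite[Section 2.3]{AAGLZ}, estimates of this kind cannot produce a uniform gap along a sequence of manifolds of growing volume. Our main result removes both the volume and the injectivity radius in dimension three.

Throughout, manifolds are closed, connected and oriented unless we say otherwise. The letters $C,c$ denote positive universal constants, which may change from line to line.

\begin{thm}[cf.\ Theorem \ref{thm:main}]\label{intro:main}
Let $M$ be a hyperbolic 3-manifold with $b_1(M)=0$, and put $H=2+1/\rho(M)$. Then
$$\lambda^*\geq H^{-CH}.$$
\end{thm}

By analogy with functions, one would hope for a power of $\rho$ on the right. No such inequality holds, and the rate in Theorem \ref{intro:main} is the correct one.

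\begin{thm}[cf.\ Theorem \ref{thm:sharp}]\label{intro:sharp}
Let $\underline\lambda(t)$ be the infimum of $\lambda^*$ over hyperbolic 3-manifolds with $b_1=0$ and $\rho\geq t$. For all small $t>0$,
$$\exp\Big(-\frac{C\log(1/t)}{t}\Big)\ \leq\ \underline\lambda(t)\ \leq\ \exp\Big(-\frac1{t\log^C(1/t)}\Big).$$
The upper bound is achieved by finite covers of a single manifold.
\end{thm}

A polynomial inequality does hold when the torsion in homology has bounded exponent. This includes all integer homology spheres.

\begin{thm}[cf.\ Theorem \ref{thm:main}]\label{intro:torsion}
Let $M$ be a hyperbolic 3-manifold with $q\cdot H_1(M;\Z)=0$ for an integer $q\geq1$, and put $H=2+1/\rho(M)$. Then $\sqrt{\lambda^*}\geq c\,q^{-2}H^{-14}$.
\end{thm}

There is also a Riemannian version, to be compared with \cite{BC} and \cite[Theorem 0.3]{Rudd26}.

\begin{thm}[cf.\ Theorem \ref{thm:riem}]
Let $M$ be a Riemannian 3-manifold with $b_1(M)=0$, sectional curvature in $[-1,1]$, and $\inj(M)\geq r$, where $r\leq1$. Put $H=2+1/h_1(M)$. Then $\lambda^*\geq (r/H)^{CH}$.
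\end{thm}

The hypothesis on $b_1$ cannot be dropped.

\begin{prop}[cf.\ Proposition \ref{prop:betti}]
There is a sequence of hyperbolic 3-manifolds with $b_1>0$ and $\rho\geq c$ along which $\lambda^*\to0$.
\end{prop}

The constant $\rho$ controls fillings of 1-cycles in $\ell^1$, and by Poincar\'e duality also in $\ell^\infty$, whereas $\lambda^*$ controls them in $\ell^2$. To interpolate, we need a single projection onto the cycles that is bounded in both norms. We obtain it by showing that $M$ is a tree of pieces whose size depends only on $\rho$. If there were no such decomposition, every surface of small area would have a well defined ``large side''. Using the isoperimetric inequality to cut surfaces into smaller closed ones, we extend this choice additively to surfaces of any area, and this leads to a contradiction.

The choice of a large side is a variant of the havens of Seymour and Thomas \cite{ST}. The work closest in method is that of Zung \cite{Zung}, who compares simplicial and de Rham filling constants, relates expansion to torsion, and builds 3-manifolds from expanding 2-complexes.

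\begin{remark}
We do not determine the logarithmic factors in Theorem \ref{intro:sharp}, and our arguments are special to dimension three. Unlike those of \cite{Rudd26}, our constants are not explicit. For large volume, Theorem \ref{intro:main} is stronger than \eqref{eq:rudd} whenever $H\log H\leq c\log\vol(M)$. For much smaller $\rho$, the bound \eqref{eq:rudd} can be the better one.
\end{remark}

\section{Filling constants}

\subsection{Cellular filling constants}

Chains have real coefficients unless they are called integral. Let $B$ be a linear map between finite dimensional spaces with chosen bases, and let $p\in\{1,2,\infty\}$. Define $F_p(B)$ to be the least constant such that every $y\in\im B$ has a preimage $x$ with $\norm x_p\leq F_p(B)\norm y_p$. Writing $B^*$ for the transpose, duality gives
\begin{equation}\label{eq:dual}
F_p(B)=F_{p'}(B^*),\qquad 1/p+1/p'=1.
\end{equation}
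For a finite cell complex $X$, set $F_p(X)=F_p(\partial\colon C_2(X)\to C_1(X))$.

A linear map is \emph{$A$-bounded} if its norm is at most $A$ on both $\ell^1$ and $\ell^\infty$. By Schur's test, its norm on $\ell^2$ is then at most $A$. We write $a\approx b$ if the ratio of $1+a$ to $1+b$ lies between $c$ and $C$.

\begin{lem}\label{lem:compare}
Let $B,B'$ be linear maps. Suppose $f,g,g',s$ are $A$-bounded maps such that $f(\im B)\subset\im B'$, $gB'=Bg'$, and $y=gfy+Bsy$ for $y\in\im B$. Then $F_p(B)\leq A^2F_p(B')+A$.
\end{lem}

\begin{proof}
If $fy=B'x'$, then $y=B(g'x'+sy)$.
\end{proof}

In particular, the lemma applies to a chain homotopy equivalence whose maps and homotopies are $A$-bounded.

\subsection{Forms and triangulations}

Let $P(M)$ be the infimum of the constants $P$ such that every exact 2-form $\xi$ on $M$ has a primitive $\omega$ with $\norm\omega_\infty\leq P\norm\xi_\infty$. The following is the de Rham theorem with $L^p$ bounds, for $p=\infty$ and $p=2$, combined with \eqref{eq:dual}.

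\begin{prop}[{\cite[Section 3, Proposition 3.2]{Zung}; see also \cite{GKS}}]\label{prop:derham}
A Riemannian 3-manifold $M$ with sectional curvature in $[-1,1]$ and $\inj(M)\geq1$ has a smooth triangulation $T$ of universally bounded geometry. In particular, each simplex is $C$-bilipschitz to a standard one, and each vertex lies in at most $D$ simplices, for a universal $D$. For any such triangulation,
$$F_1(T)\approx P(M)\qquad\text{and}\qquad F_2(T)\approx1/\sqrt{\lambda^*}.$$
\end{prop}

The description of Ma\~n\'e's strict critical value in \cite[Lemma 1.5]{Rudd26} gives, for every 1-form $\omega$,
$$\inf_{d\eta=0}\norm{\omega+\eta}_\infty\leq\sup_\alpha\frac1{\ell(\alpha)}\int_\alpha\omega,$$
where $\alpha$ ranges over rationally nullhomologous loops. By Stokes' theorem the right side is at most $\norm{d\omega}_\infty/h_1(M)$. Hence
\begin{equation}\label{eq:mane}
P(M)\leq1/h_1(M).
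\end{equation}

Hyperbolic geometry enters the lower bounds only through the next lemma.

\begin{lem}\label{lem:hyp}
Let $M$ be a hyperbolic 3-manifold with $b_1(M)=0$. Then
$$1/h_1(M)\leq1+4\pi/\rho(M)\qquad\text{and}\qquad\inj(M)\geq c\min\{1,h_1(M)\}^2.$$
\end{lem}

\begin{proof}
Lift a loop $\alpha$ to the cover corresponding to $\langle\alpha\rangle$. Let $\gamma$ be the core geodesic of this cover, or a point if $\alpha$ is nullhomotopic. Join each point of $\alpha$ to its nearest point on $\gamma$. Along a segment of length $u$, the normal Jacobi field of this family at distance $u'$ from $\gamma$ has norm at most $|\dot\alpha|\cosh u'/\cosh u$. So the segments sweep out area at most $\ell(\alpha)$. Straightening surfaces gives $\sarea(\gamma)\leq4\pi\scl(\gamma)$; see \cite{Cal,LS}. Since $\ell(\gamma)\leq\ell(\alpha)$, the first claim follows.

Now let $\gamma$ be a shortest closed geodesic, of length $\ell=2\inj(M)$. If $\ell$ is less than a universal constant, then $\gamma$ has an embedded tube of radius $R\geq2$ with $e^{2R}\geq c/\ell$ \cite{Mey}. In the tube, let $u$ be the distance to $\gamma$, and let $dt$ be the pullback of arc length on $\gamma$ under nearest point projection. This form is closed, and $|dt|=1/\cosh u$. Put $\omega=\chi(u)\,dt$, where $\chi$ decreases from $1$ to $0$ on $[R-1,R]$ with $|\chi'|\leq2$. Then
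$$\ell=\int_\gamma\omega\leq\norm{d\omega}_\infty\sarea(\gamma)\leq Ce^{-R}\ell/h_1(M),$$
so $h_1(M)\leq C\sqrt\ell$.
\end{proof}

\section{Isoperimetry and separating surfaces}\label{sec:sep}

In this section $T$ is a triangulation of a 3-manifold $M$ with $b_1(M)=0$, and each vertex lies in at most $D$ simplices. We put $F=2+F_1(T)$. Distances are measured in the 1-skeleton, and $\beta(R)\leq D^{R+1}$ is the largest number of vertices in a ball of radius $R$. Note that $H_2(M;\Z)\cong H^1(M;\Z)=0$.

\subsection{Minimal fillings and divergence}

\begin{lem}\label{lem:weight}
Let $\psi$ be a 1-Lipschitz function on the vertices, and let $\e=1/(6F)$. Give each simplex $\sigma$ the weight $W(\sigma)=\max_{v\in\sigma}e^{-\e\psi(v)}$, and let $\norm\cdot_W$ be the weighted $\ell^1$ norm. If $S$ is a filling of a 1-cycle $z$ with least $\ell^1$ norm, then $\norm S_W\leq2F\norm z_W$.
\end{lem}

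\begin{proof}
Let $S_t$ be the restriction of $S$ to the triangles with $W>t$. Then $\norm{S_t}_1\leq F\norm{\partial S_t}_1$, since otherwise we could replace $S_t$ by a smaller chain with the same boundary. For each edge $e$,
$$|\partial S_t(e)|\leq \mathbf 1_{W(e)>t}|z(e)|+\sum_{\sigma\supset e}|S(\sigma)|\,\big(\mathbf 1_{W(\sigma)>t}-\mathbf 1_{W(e)>t}\big).$$
Sum over $e$, integrate over $t>0$, and use $0\leq W(\sigma)-W(e)\leq\e W(\sigma)$. This gives $\norm S_W\leq F\norm z_W+3\e F\norm S_W$.
\end{proof}

Fix a vertex $o$, and let $f=d(o,\cdot)$. For each vertex $x$, fix a geodesic $[o,x]$. For an integer $a\geq0$, let $x_a$ be the point of $[o,x]$ at distance $\min\{a,f(x)\}$ from $o$. The next lemma is a quantitative form of the principle that a linear homological isoperimetric inequality implies hyperbolicity; compare \cite{Ger,HT}.

\begin{lem}\label{lem:diverge}
If $x$ and $y$ are joined by an edge path $\alpha$ of length at most $\ell$ on which $f\geq a$, then $d(x_a,y_a)\leq CF\log(F+\ell)$.
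\end{lem}

\begin{proof}
Let $\delta=d(x_a,y_a)\leq2a$. We may assume $\delta\geq100$. Define $\Phi=(s,t)\colon M\to\R^2$ on vertices by $\Phi(v)=(a-f(v),d(x_a,v))$, and extend affinely. Consider the loop $z=[o,x]\cdot\alpha\cdot[y,o]$. Its part with $s>0$ consists of $[o,x_a)$, where $t=s$, and $(y_a,o]$, where $t\geq\delta-s$.

Let $p=(\delta/4,\delta/2)$. The loop $\Phi(z)$ stays at sup-distance at least $\delta/10$ from $p$. It crosses the line $s=\delta/4$ exactly twice, once above $p$ and once below. So it has winding number $\pm1$ about $p$. Move $p$ slightly, off the images of all edges, and put $\psi=\norm{\Phi-p}_\infty$.

For any filling $S$ of $z$, the winding number is a signed sum of the coefficients of the triangles whose images contain $p$. These triangles have $\psi\leq1$, so $\norm S_W\geq e^{-\e}$. On $z$ we have both $\psi\geq\delta/11$ and $\psi\geq|s-\delta/4|-1$, and $s$ changes at unit speed along the two geodesics. Lemma \ref{lem:weight} therefore gives
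$$e^{-\e}\leq2F\norm z_W\leq2Fe^{-\e\delta/22}(\ell+C/\e).\qedhere$$
\end{proof}

Two triangles are \emph{adjacent} if they share an edge, so each has at most $3D$ neighbours. The \emph{cost} of a partition of a set of triangles is the number of adjacent pairs lying in different parts. We allow empty parts. Put $\eta=1/(100DF)$.

\begin{lem}\label{lem:partition}
There is an integer $K$ with $4\leq K\leq D\beta(CF\log F)$ such that every set $\Sigma$ of triangles has a partition of cost at most $\eta|\Sigma|$ into parts of size at most $K$.
\end{lem}

\begin{proof}
Let $f(\sigma)$ be the minimum of $f$ on the vertices of $\sigma$. It differs by at most one on adjacent triangles. Put $w=\lceil3D/\eta\rceil$, and divide $\Sigma$ into slabs $\{a\leq f<a+w\}$, with $a$ in a fixed residue class modulo $w$. Each adjacent pair is separated for at most one residue class, so some class gives cost at most $\eta|\Sigma|/2$.

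Suppose two triangles are joined by a chain of at most $\ell$ adjacencies within one slab. By Lemma \ref{lem:diverge}, applied at height $\max\{a,0\}$, their lowest vertices are at distance at most $R=2w+CF\log(F+\ell+1)$. So a ball of radius $\ell$ in the adjacency graph of any subset of a slab has at most $K=D\beta(R)\leq D^{R+2}$ elements. Take $\ell=\lceil C_1F^3\rceil$, with $C_1$ a large universal constant. Then $R\leq CF\log F$ and $(1+\eta/(6D))^\ell>K$.

We finish with the usual ball-growing argument \cite{Awe}. By the last inequality, about any triangle there is a ball $B$ of radius less than $\ell$ with at most $\eta|B|/(6D)$ neighbours in the rest of the slab. Make $B$ a part, at cost at most $\eta|B|/2$, and repeat in what remains.
\end{proof}

\subsection{Cutting surfaces}

In codimension one, real fillings can be rounded to integral ones at no cost. This observation goes back to Federer \cite{Fed}.

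\begin{lem}\label{lem:round}
If $z$ bounds an integral 2-chain, then it bounds an integral 2-chain $S$ with $\norm S_1\leq F\norm z_1$.
\end{lem}

\begin{proof}
Let $z=\partial S_0$ with $S_0$ integral. A least real filling has the form $S_0+\partial v$, where $v$ is a function on the coherently oriented tetrahedra. For $t\in[0,1]$, put $S^t=S_0+\partial\lfloor v+t\rfloor$. Each coefficient of $S^t$ is the floor or ceiling of the corresponding coefficient of $S_0+\partial v$, and has that coefficient as its mean over $t$. Hence $\int_0^1\norm{S^t}_1dt=\norm{S_0+\partial v}_1$, and some $S^t$ will do.
\end{proof}

For a set $\Sigma$ of triangles, let $I(\Sigma)$ be the group of integral 3-chains whose boundary is supported in $\Sigma$.

\begin{lem}\label{lem:split}
Let $\{\Sigma_j\}$ be a partition of $\Sigma$ of cost $J$. There is a set $\Xi$ of at most $2DFJ$ triangles such that $I(\Sigma)\subset\sum_jI(\Sigma_j\cup\Xi)$.
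\end{lem}

\begin{proof}
The group $I(\Sigma)$ is generated by the fundamental chains $E_i$ of the regions into which $\Sigma$ cuts $M$. Let $y_{ij}$ be the restriction of $\partial E_i$ to $\Sigma_j$. If all triangles of $\Sigma$ at an edge $e$ lie in one part, then $\partial y_{ij}(e)=0$, because $\partial\partial E_i=0$. There are at most $J$ other edges. Each lies in at most $D$ triangles, and each triangle occurs in at most two of the $y_{ij}$, with coefficient $\pm1$. So $\sum_{i,j}\norm{\partial y_{ij}}_1\leq2DJ$.

Choose integral fillings $S_{ij}$ of $\partial y_{ij}$ by Lemma \ref{lem:round}, and let $\Xi$ be the union of their supports. Then $|\Xi|\leq2DFJ$. Since $H_2(M;\Z)=0$, we have $y_{ij}-S_{ij}=\partial v_{ij}$ with $v_{ij}\in I(\Sigma_j\cup\Xi)$. Finally, $E_i-\sum_jv_{ij}\in I(\Xi)$.
\end{proof}

For $k\geq4$, a \emph{character of order $k$} is a function
$$m\colon\bigcup_{|\Sigma|\leq k}I(\Sigma)\to\Z$$
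that is additive on each of these groups, and satisfies $m([M])=1$ and $m(\tau)=0$ for every tetrahedron $\tau$. One should think of $m(u)$ as the value of $u$ on the large side of $\partial u$. The following is the main step of the paper.

\begin{prop}\label{prop:nochar}
With $K$ as in Lemma \ref{lem:partition}, there is no character of order $2K$.
\end{prop}

\begin{proof}
We show that a character $m$ of order $k\geq2K$ yields one of order $2k$. After finitely many doublings we obtain a homomorphism $C_3(T;\Z)\to\Z$ that vanishes on every tetrahedron but not on their sum $[M]$, which is absurd.

We first note the following.
\begin{itemize}
\item[$(*)$] Let the sets $\Sigma_j$ be disjoint, with $|\Sigma_j|\leq k/2$, and let $|\Xi|\leq k/2$. For $u_j\in I(\Sigma_j\cup\Xi)$, the number $\sum m(u_j)$ depends only on $\sum u_j$.
\end{itemize}
Indeed, suppose $\sum u_j=0$. A triangle of $\Sigma_j\setminus\Xi$ can occur only in $\partial u_j$, so it does not occur at all. Thus every $u_j$ lies in $I(\Xi)$, and $\sum m(u_j)=0$.

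Now let $|\Sigma|\leq2k$. By Lemma \ref{lem:partition}, there is a partition $\{\Sigma_j\}$ of cost at most $2\eta k$ with $|\Sigma_j|\leq k/2$. Lemma \ref{lem:split} provides $\Xi$ with $|\Xi|\leq k/25$. Write $u\in I(\Sigma)$ as $\sum u_j$ with $u_j\in I(\Sigma_j\cup\Xi)$, and define
$$m'(u)=\sum_jm(u_j).$$
By $(*)$, this is a well defined homomorphism on $I(\Sigma)$.

We must check that $m'(u)$ does not depend on the choices. Let $\Sigma'$, $\{\Sigma'_l\}$, $\Xi'$ and $u=\sum u'_l$ be a second set of choices, with $u\in I(\Sigma')$. Then $u\in I(\Sigma\cap\Sigma')$, and the partition $\{\Sigma_j\cap\Sigma'_l\}$ of $\Sigma\cap\Sigma'$ has cost at most $4\eta k$. By Lemma \ref{lem:split},
$$u=\sum_{j,l}u_{jl},\qquad u_{jl}\in I\big((\Sigma_j\cap\Sigma'_l)\cup\Xi''\big),\qquad|\Xi''|\leq2k/25.$$
Applying $(*)$ to $\{\Sigma_j\}$ and $\Xi\cup\Xi''$, and then using additivity on $I(\Sigma_j\cup\Xi'')$, we get
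$$\sum_jm(u_j)=\sum_jm\Big(\sum_lu_{jl}\Big)=\sum_{j,l}m(u_{jl}).$$
By symmetry this also equals $\sum_lm(u'_l)$.

Finally, if $|\Sigma|\leq k/2$ we may use the partition with one part, so $m'=m$ on $I(\Sigma)$. In particular $m'([M])=1$ and $m'(\tau)=0$ for each tetrahedron $\tau$.
\end{proof}

When the torsion has small exponent there is a much better bound. We use Gromov's method of filling simplices one dimension at a time \cite{Gro}; compare the overlap argument in \cite{Zung}.

\begin{prop}\label{prop:torsion}
If $q\cdot H_1(M;\Z)=0$, there is no character of order $CqF^2\log F$.
\end{prop}

\begin{proof}
Let $\mathcal R\supset T$ be the Rips complex whose simplices are the vertex sets of diameter at most $R=CF\log F$. Let $x,y$ be adjacent vertices. Either $f(x),f(y)\geq a$, and Lemma \ref{lem:diverge} applies, or else $x_a=x$ and $y_a=y$. Also $d(x_a,x_{a+1})\leq1$. So for a suitable $C$, the maps $x\mapsto x_a$ are simplicial maps $T\to\mathcal R$, and consecutive ones are contiguous. They connect the constant map to the inclusion. Hence $[M]$ is an integral boundary in $\mathcal R$.

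Suppose $m$ is a character of order $30qRF$. We extend multiplication by $q$ on $C_*(T;\Z)$ to a chain map $\Psi\colon C_{\leq3}(\mathcal R;\Z)\to C_*(T;\Z)$. Send each new edge to $q$ times a geodesic. Send each new triangle $\sigma$ to an integral filling of $\Psi\partial\sigma$ of norm at most $3qRF$, which exists by the hypothesis and Lemma \ref{lem:round}. Send each 3-simplex $\tau$ to the unique integral chain $u$ with $\partial u=\Psi\partial\tau$ and $m(u)=0$. For $\tau\in T$, this chain is $q\tau$.

For a 4-simplex $\xi$, the images of its five faces lie in a single $I(\Sigma)$ with $|\Sigma|\leq30qRF$. So $\Psi\partial\xi$ is a multiple of $[M]$ on which $m$ vanishes, that is, $\Psi\partial\xi=0$. It follows that $q[M]=\Psi[M]=0$, a contradiction.
\end{proof}

\section{Tree-partitions and the spectral gap}

We keep the notation of Section \ref{sec:sep}. A \emph{tree-partition} of a graph is a partition of its vertices into \emph{bags} such that the quotient graph, with loops and repeated edges removed, is a forest. We need two facts from graph theory.
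\begin{enumerate}
\item Suppose that for every vertex set $A$, one can delete at most $k$ vertices so that each remaining component contains at most half of $A$. Then the treewidth is at most $Ck$ \cite{RS,HW}.
\item A graph of treewidth $k\geq1$ and maximum degree $\Delta$ has a tree-partition with bags of size less than $\frac52(k+1)(\frac72\Delta-1)$ \cite[Theorem 1]{Wood}; see also \cite{DO}.
\end{enumerate}

\begin{lem}\label{lem:proj}
If there is no character of order $k$, then there is a $Ck$-bounded projection $\Pi$ from $C_1(T)$ onto the 1-cycles.
\end{lem}

\begin{proof}
Suppose that some vertex set $A$ cannot be split as in (1) by deleting $3k$ vertices. For $|\Sigma|\leq k$, delete the vertices of the triangles in $\Sigma$, and let $B_\Sigma$ be the component containing more than half of $A$. Each $u\in I(\Sigma)$ is constant on the tetrahedra having a vertex in $B_\Sigma$. Call this constant $m(u)$. It does not depend on $\Sigma$, since any two of the sets $B_\Sigma$ meet. Then $m$ is a character of order $k$, contrary to the hypothesis. So by (1) and (2), the 1-skeleton has a tree-partition with bags of size at most $Ck$.

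Replace each bag by its connected components, and let $\Gamma$ be the new quotient graph. Every triangle has two vertices in one old bag, hence in one new bag. So the map $C_1(T)\to C_1(\Gamma)$ kills boundaries. Since $b_1(M)=0$, it kills all cycles. But it is onto on cycles, because the bags are connected. Hence $\Gamma$ is a tree.

Form a spanning tree of the 1-skeleton from a spanning tree in each bag and one edge for each edge of $\Gamma$. Let $\Pi e$ be the fundamental cycle of $e$, which is zero for tree edges. It lies in the union of the bags containing the ends of $e$. So each row and each column of $\Pi$ has at most $Ck$ nonzero entries, all equal to $\pm1$.
\end{proof}

\begin{prop}\label{prop:interp}
If there is no character of order $k$, then $F_2(T)\leq Ck^2F$.
\end{prop}

\begin{proof}
Let $T^\vee$ be the dual cell decomposition. Its boundary map $C_2(T^\vee)\to C_1(T^\vee)$ is identified with $\partial^*\colon C_1(T)\to C_2(T)$. The barycentric subdivision refines both $T$ and $T^\vee$, with finitely many local models. So there are $C$-bounded chain equivalences $f\colon C_*(T^\vee)\to C_*(T)$ and $g\colon C_*(T)\to C_*(T^\vee)$, with $1-gf=\partial s+s\partial$ for a $C$-bounded $s$. By \eqref{eq:dual} and Lemma \ref{lem:compare},
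$$F_\infty(T)=F_1(T^\vee)\leq CF.$$

The map $g\Pi f+\partial s$ is a $Ck$-bounded projection of $C_1(T^\vee)$ onto its cycles, that is, onto $\im\partial^*$. Its transpose $Q$ is a $Ck$-bounded operator on $C_2(T)$ with $\ker Q=\ker\partial$ and $\partial Q=\partial$.

For $y\in C_1(T)$, put $Gy=QS$, where $S$ is any filling of $\Pi y$. This does not depend on $S$, so $G$ is linear. Choosing $S$ optimally for $\ell^1$, and then for $\ell^\infty$, shows that $G$ is $Ck^2F$-bounded. The same bound therefore holds on $\ell^2$. Since $\partial Gz=z$ for every cycle $z$, the claim follows.
\end{proof}

\begin{thm}\label{thm:riem}
Let $M$ be a Riemannian 3-manifold with $b_1(M)=0$, sectional curvature in $[-1,1]$, and $\inj(M)\geq r$, where $r\leq1$. Let $H\geq2+1/h_1(M)$. Then $\lambda^*\geq(r/H)^{CH}$. If $q\cdot H_1(M;\Z)=0$, then also
$$1/\sqrt{\lambda^*}\leq Cq^2H^5r^{-4}\log^2(H/r).$$
\end{thm}

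\begin{proof}
Multiply lengths by $1/r$ and take the triangulation $T$ of Proposition \ref{prop:derham}. Together with \eqref{eq:mane}, that proposition gives, in terms of the original metric,
$$F\leq CH/r,\qquad1/\sqrt{\lambda^*}\leq Cr(1+F_2(T)).$$
By Proposition \ref{prop:interp}, we have $1/\sqrt{\lambda^*}\leq CHk^2$ whenever there is no character of order $k$. The second claim now follows from Proposition \ref{prop:torsion}.

In the original metric, each tetrahedron has diameter at most $Cr$ and volume at least $cr^3$. Volume comparison gives $\beta(R)\leq Cr^{-3}e^{CrR}$. Since $H/r\geq2$, the constant of Lemma \ref{lem:partition} satisfies $K\leq(H/r)^{CH}$. Proposition \ref{prop:nochar} gives the first claim.
\end{proof}

\begin{thm}[cf.\ Theorems \ref{intro:main} and \ref{intro:torsion}]\label{thm:main}
Let $M$ be a hyperbolic 3-manifold with $b_1(M)=0$, and put $H=2+1/\rho(M)$. Then $\lambda^*\geq H^{-CH}$. If $q\cdot H_1(M;\Z)=0$, then also $\sqrt{\lambda^*}\geq c\,q^{-2}H^{-14}$.
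\end{thm}

\begin{proof}
By Lemma \ref{lem:hyp}, Theorem \ref{thm:riem} applies with $r=cH^{-2}$ and with $13H$ in place of $H$.
\end{proof}

\section{Examples}

We first construct 2-complexes for which $F_2$ is much larger than $F_1$ and $F_\infty$. We then transfer their filling constants to hyperbolic 3-manifolds.

\subsection{Two-complexes}

A 2-complex has \emph{complexity at most $\Delta$} if its 2-cells are attached along edge loops of length at most $\Delta$, and each vertex has degree at most $\Delta$ and is visited at most $\Delta$ times by these loops.

\begin{prop}\label{prop:complex}
For $n=2^k$ with $k\geq2$, there is a finite connected 2-complex $X$ of complexity at most $Ck$ with $b_1(X)=b_2(X)=0$ and
$$F_1(X),\,F_\infty(X)\leq Cnk^2,\qquad F_2(X)\geq c\,2^{n/2}/\sqrt n.$$
\end{prop}

The complex is a long, thick tube with a piece of the hyperbolic plane attached along its length. A cycle going around that piece can spread out in the tube, which makes its $\ell^2$ norm small. Its filling cannot spread out.

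\begin{proof}
\emph{Step 1: graphs and moves.} Let $Q_j$ be the graph of the $j$-cube, with coordinate flips $\tau_1,\dots,\tau_j$. Label the vertices of $Q_k$ by $1,\dots,n$, and call them \emph{positions}. Let $\sigma_i$ be the coordinate flips of $\{0,1\}^m$. For $0\leq m\leq n$, the graph $Y_m$ consists of the copies $\{x\}\times Q_k$ for $x\in\{0,1\}^m$, whose edges we call \emph{inner}, together with an \emph{$i$-rung} joining $(x,i)$ to $(\sigma_ix,i)$ for all $x$ and all $i\leq m$.

A \emph{move} from one graph to another is a map $\pi$ on vertices and a linear map $P$ on 1-chains with $\partial P=\pi\partial$. For an involution $\sigma$ of a graph taking each vertex to a neighbour, put
$$R_\sigma v=\tfrac12[\sigma v,v],\qquad P_\sigma\phi=\tfrac12(\phi+\sigma\phi)+R_\sigma\partial\phi,$$
so that $\partial P_\sigma=\partial$. We use four kinds of move. In the first three, $\pi$ is the identity.
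\begin{itemize}
\item[$(a_i)$] Add $i$-rungs to $Y_m$ at all other positions, and take $P=P_{\sigma_i}$.
\item[$(b_i)$] The positions carrying $i$-rungs form a subcube containing $i$. Keep only the $i$-rungs over one facet of it containing $i$. The map $P$ sends each deleted rung to the path of length three through the neighbouring retained rung, and fixes all other edges.
\item[$(c_l)$] Keep the graph. Apply $P_{\tau_l}$ to the inner part of a chain, and fix the rung part.
\item[$(d)$] Fold $Y_m$ onto $Y_{m-1}$ by forgetting $x_m$, or fold $Q_j$ onto $Q_{j-1}$.
\end{itemize}
A \emph{round} on $Y_m$, for $m\geq1$, consists of the following moves for $i=1,\dots,m$ in turn: $a_i$, then $k$ moves $b_i$, then $c_1,\dots,c_k$. A round on $Q_j$ consists of $c_1,\dots,c_j$. Perform $2^n$ rounds on $Y_n$. Then alternate folds and rounds, passing through $Y_0=Q_k$, until the point $Q_0$ is reached. Let $Y^t$ be the graph after $t$ moves, and $(\pi_t,P_t)$ the next move.

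\emph{Step 2: the tube.} Take the disjoint union of the $Y^t$, and add a \emph{time edge} $[v]$ from each vertex $v$ of $Y^t$ to $\pi_tv$. For each edge $e$ of $Y^t$, attach a 2-cell along a loop of bounded length representing the integral cycle $2(e-P_te+[\partial e])$. The result $X_0$ is connected and has complexity at most $Ck$.

A 1-cycle $z$ of $X_0$ has components $z_t\in C_1(Y^t)$ and $[y_t]$, where $y_t\in C_0(Y^t)$ and $y_t=\pi_{t-1}y_{t-1}+\partial z_t$. Define
$$\phi_0=z_0,\qquad\phi_{t+1}=P_t\phi_t+z_{t+1}.$$
By induction $\partial\phi_t=y_t$. So the 2-chain with coefficients $\frac12\phi_t(e)$ fills $z$, and the recursion shows that it is the only filling. Thus $b_1(X_0)=b_2(X_0)=0$.

\emph{Step 3: fillings in the tube.} Let $\phi$ denote the whole family $(\phi_t)$. We claim:
\begin{itemize}
\item[(i)] $\norm\phi_1\leq Cnk^2\norm z_1$;
\item[(ii)] if $\norm{z_t}_\infty\leq1$ and $\sum_g|y_t(x,g)|\leq2n$ for all $t$ and $x$, where $g$ runs over positions, then $\norm\phi_\infty\leq Cnk^2$.
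\end{itemize}
Write $\phi=\phi'+\phi''$ for the inner and rung parts.

The move $a_i$ erases the $i$-rung part and replaces it by $R_{\sigma_i}y_t$. Every other move acts on this part independently of the rest, without increasing its $\ell^1$ norm. While $i$-rungs exist, at most $3nk$ moves have occurred since the last $a_i$ or the start, and at most one of them is a fold. Each $y_t$ is used for at most one $i$. Summing over $t$ and $i$ gives $\norm{\phi''}_1\leq Cnk\norm z_1$.

Under the hypothesis of (ii), consider the sum of $|\phi_t|$ over the $i$-rungs between $\{x\}\times Q_k$ and $\{\sigma_ix\}\times Q_k$, maximized over $x$. It is at most $3n$ just after $a_i$. The $k$ steps $b_i$ add at most $n$ in total. Every other step adds at most $1$, except that a fold may first double it. So $\norm{\phi''}_\infty\leq Cnk$.

The move $c_l$ erases the inner part in direction $l$ and replaces it by $R_{\tau_l}\partial\phi'_t$. Here $\partial\phi'_t=y_t-\partial\phi''_t$, and each vertex meets at most two rungs. The other moves average this part, fold it, or add to it a chain of norm at most $2\norm{\phi''_t}_p$. At most $2k+2$ moves have occurred since the last $c_l$ or the start, and at most one of them is a fold. Hence $\norm{\phi'}_p\leq Ck(\norm z_p+\norm{\phi''}_p)$ for $p=1,\infty$. This proves (i) and (ii).

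\emph{Step 4: the disc.} Put $L=2^n$. For $t\leq L$, the graph $Y^t$ contains $Y_n$ and has the same vertices. Let $v_t\in Y^t$ be the vertex $(0,1)$. The $v_t$ lie on a path of time edges.

Take vertices $w_{j,a}$ for $0\leq j\leq n$ and $0\leq a\leq2^{n-j}$, with $w_{0,a}=v_a$. For $j\geq1$, add horizontal edges $w_{j,a}w_{j,a+1}$ and vertical edges $w_{j,a}w_{j-1,2a}$, and fill in the $2^n-1$ pentagons. This attaches a disc to $X_0$ along the path. The resulting complex $X$ collapses to $X_0$.

For a cycle $z$ of $X$, there is a unique 2-chain $S$ on the disc such that $z-\partial S$ lies in $X_0$. Solving from the top pentagon downwards gives $\norm S_\infty\leq n\norm z_\infty$. So if $\norm z_\infty\leq1$, then $z-\partial S$ satisfies the hypothesis of (ii). Hence $F_\infty(X)\leq Cnk^2$.

Collapsing each $Y^t$ to $v_{\min\{t,L\}}$ sends $z$ to a cycle $\bar z$ in the disc with $\norm{\bar z}_1\leq\norm z_1$. We have $\bar z=\partial S$, since the difference is a cycle in a path. Suppose a pentagon $\sigma$ has lower edges $e',e''$, with pentagons $\sigma',\sigma''$ beneath them. Then
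$$2|S(\sigma)|\leq|S(\sigma')|+|S(\sigma'')|+|\bar z(e')|+|\bar z(e'')|,$$
where the first two terms on the right are absent in the bottom row. Summing gives $\norm S_1\leq\norm z_1$. With (i), this gives $F_1(X)\leq Cnk^2$.

\emph{Step 5: a cycle that is hard to fill in $\ell^2$.} Start with a unit mass at $(0,1)\in Y_n$. For $i=1,\dots,n$, move all the mass along shortest inner paths to position $i$, and send half of it across the $i$-rungs. Stage $i$ is a flow of $\ell^2$ norm at most $\sqrt{k+1}\,2^{(1-i)/2}$. So the total flow $\theta$ has $\norm\theta_2\leq C\sqrt k$, and it ends at the uniform distribution on $2^n$ vertices.

Form a cycle $z$ as follows. Follow $\theta$ in $Y^0$, then $L$ layers of time edges with coefficient $2^{-n}$, then $-\theta$ in $Y^L$, and return along the $2n+1$ free boundary edges of the disc. The time edges contribute $L\cdot2^n\cdot4^{-n}=1$ to $\norm z_2^2$, so $\norm z_2\leq C\sqrt n$. The unique filling of $z$ has coefficient $\pm1$ on all $2^n-1$ pentagons.
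\end{proof}

\begin{lem}\label{lem:degree}
A finite connected 2-complex $X$ of complexity at most $\Delta$, where $\Delta\geq2$, is homotopy equivalent to a flag simplicial 2-complex $X'$ of universally bounded degree, such that $1+F_p(X)$ and $1+F_p(X')$ agree up to a factor $\Delta^C$.
\end{lem}

\begin{proof}
Replace each vertex by a path, with one old edge ending at each of its vertices. This gives a graph $\Gamma$ of degree at most three. The attaching loops become loops in $\Gamma$ of length at most $\Delta^2$, each meeting at most $\Delta^2$ others. Colour them with $\Delta^2+1$ colours so that loops of one colour are disjoint.

In $\Gamma\times[0,\Delta^C]$, give each colour its own interval of heights, of length $\Delta^2+1$. Lift each loop into its interval, rising one unit after each edge and descending vertically at the end. Each vertex is now visited at most twice. Attach the 2-cells along the lifts, triangulate all cells by zigzags, and subdivide barycentrically three times.

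The chain equivalences for these operations are given by collapsing the paths, projecting along the intervals, and subdividing cells. Their inverses and homotopies are given by sums along those paths, intervals and zigzags. All of these maps are $\Delta^C$-bounded, so Lemma \ref{lem:compare} applies.
\end{proof}

\subsection{Hyperbolic manifolds}

Given a surjection $\pi_1(Z,*)\to G$, let $\widetilde Z$ be the corresponding cover and $\widetilde*$ the preimage of the base point. The \emph{Alexander module} is the $\Z G$-module $\cA(Z)=H_1(\widetilde Z,\widetilde*;\Z)$. For a cell structure with one vertex, it is the cokernel of $C_2(\widetilde Z)\to C_1(\widetilde Z)$. For matrices over $\Z G$, a star denotes the conjugate transpose.

\begin{lem}\label{lem:surgery}
Let $G$ be a group with a finite presentation, let $\partial\colon C_2\to C_1$ be the integral boundary map of its Cayley complex, and let $A=A^*$ be a $\Z G$-endomorphism of $C_2$. There is a hyperbolic 3-manifold $N$ and a surjection $\pi_1N\to G$ such that $\cA(N)$ is presented by the direct sum of
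$$B\colon C_2\oplus C_1\to C_1\oplus C_2,\qquad B(S,\omega)=2(\partial S,\ AS+\partial^*\omega),$$
and a $1\times1$ matrix $j+\theta$, where $\theta\in\Z G$ and $j\geq\norm\theta_1+1$ is an integer.
\end{lem}

\begin{proof}
Let $V$ be a planar surface formed from a disc and one band for each generator. Choose a framed link $L\subset V\times[0,1]$ whose components represent the relators. Let $N_0$ be obtained from the double of the handlebody $V\times[0,1]$ by surgery on $L$. Meridians and longitudes of $L$ map trivially to $G$, so $\pi_1N_0$ surjects onto $G$. The components of $\widetilde L$ are closed curves indexed by the 2-cells $\sigma$ of the Cayley complex.

The surface $V\times\{0\}$ is a retract of the link complement, and the relative first homology in the cover is free on the meridians. So $\cA(V\times[0,1]\setminus L)=C_1\oplus C_2$. Pushing a longitude down to $\widetilde V\times\{0\}$ shows that its class is $(\partial\sigma,\Lambda\sigma)$. Here the coefficient of $\sigma'\neq\sigma$ in $\Lambda\sigma$ is the signed number of crossings of $\sigma$ over $\sigma'$, and the coefficient of $\sigma$ is determined by the framing. Doubling attaches 2-cells along the boundaries of the cocore discs of the 1-handles. Such a boundary is the signed sum of the meridians of the strands through the disc, so it has class $(0,\partial^*e)$. Therefore $\cA(N_0)$ is presented by
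$$(S,\omega)\mapsto(\partial S,\ \Lambda S+\partial^*\omega).$$

The entries of $\Lambda-\Lambda^*$ are the intersection numbers of the projected curves in $\widetilde V$. Recording the intersections of each curve with the edges of the spine of $\widetilde V$ gives a map $J\colon C_2\to C_1$ with $\Lambda-\Lambda^*=\partial^*J$.

We now modify $L$. Replacing each component by a connected 2-cable, suitably framed, changes $(\partial,\Lambda)$ to $(2\partial,4\Lambda)$. Clasping two strands along an arc changes a symmetric pair of entries of $\Lambda$, and their translates, by $\pm1$. The arc can be chosen to join any two components of $\widetilde L$. So clasps and changes of framing can add any matrix $Z+Z^*$. With $Z=A-2\Lambda$, we arrive at $(2\partial,\ 2A+2\partial^*J)$. After the substitution $\omega\mapsto\omega-JS$, the presentation of $\cA(N_0)$ is $B$.

To make the manifold hyperbolic we do surgery on a nullhomotopic knot, as in \cite{BW}. By Myers \cite[Theorem 1.1]{Myers} and Thurston's hyperbolization theorem, every knot in a closed oriented 3-manifold is homotopic to one with hyperbolic complement. Take such a knot $\kappa\subset N_0$ that is nullhomotopic. The kernel of the surjection $\cA(N_0\setminus\kappa)\to\cA(N_0)$ is generated by the meridian $\mu$. A lift of $\kappa$ bounds a singular disc, and intersection numbers with the translates of this disc define a map $\cA(N_0\setminus\kappa)\to\Z G$ sending $\mu$ to $1$. So
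$$\cA(N_0\setminus\kappa)\cong\cA(N_0)\oplus\Z G\mu.$$
A longitude vanishes in $\cA(N_0)$, so it equals $\theta\mu$ for some $\theta\in\Z G$. Surgery with integer coefficient $j$ imposes the relation $(j+\theta)\mu=0$. For large $j$, the result $N$ is hyperbolic by Thurston's Dehn surgery theorem.
\end{proof}

\begin{prop}\label{prop:realize}
There is a hyperbolic 3-manifold $N$ with the following property. For each finite connected flag simplicial 2-complex $X$ obeying the degree bound of Lemma \ref{lem:degree}, there is a finite cover $M$ of $N$ with $b_1(M)=b_1(X)+b_2(X)$ and
$$1/\rho(M)\leq C\big(1+F_1(X)+F_\infty(X)\big),\qquad1/\sqrt{\lambda^*(M)}\approx F_2(X).$$
\end{prop}

\begin{proof}
\emph{Step 1: a group independent of $X$.} Colour the edges of $X$ with a universal number of colours, so that distinct edges of one colour are at distance more than three. Let $s_i$ be the involution of the vertex set $\Omega$ that exchanges the ends of each edge of colour $i$ and fixes the other vertices. For a triple of colours $\nu=(i<j<l)$, each component of the subgraph with these colours has at most three edges, hence at most four vertices. So $r_\nu=(s_is_js_l)^{12}$ acts trivially, and the group
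$$G=\langle s_i\mid s_i^2,\ r_\nu\rangle$$
acts transitively on $\Omega$.

A matrix over $\Q G$ acts on sums of copies of $\R^\Omega$. The operator is bounded independently of $\Omega$, and the star becomes the transpose. From now on, $C_1$ and $C_2$ denote the real chain groups of the cover of the presentation complex with vertex set $\Omega$.

Put $E=\bigoplus_i\frac12(1-s_i)$ on $C_1$. This is an orthogonal projection. Its image is identified with $C_1(X)$, each edge having squared norm $\frac12$. Under this identification, $E$ sends a path to the path it traces in $X$.

Let $\partial_\nu\colon\R^\Omega\to C_1$ be the boundary map on the $r_\nu$-cells. Then $E\partial_\nu$ vanishes at the vertices of those $\nu$-coloured components that are trees. Every other component bounds a triangle of $X$. The word $r_\nu$, read from its three vertices, goes around it $12$, $-6$ and $-6$ times. Since $\frac32(12^2+6^2+6^2)=324$, the operator $\partial_\nu^*E\partial_\nu/324$ is an orthogonal projection, with one dimension for each such triangle. Thus
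$$A=\bigoplus_i\tfrac12(1-s_i)\ \oplus\ \bigoplus_\nu\big(1-\partial_\nu^*E\partial_\nu/324\big)$$
is a matrix over $\Q G$, independent of $X$, which acts on $C_2$ as an orthogonal projection. Let $N$ and $B$ be given by Lemma \ref{lem:surgery} for a positive multiple of $A$ with integer coefficients. Let $M$ be the cover of $N$ determined by $\Omega$.

\emph{Step 2: filling constants of $M$.} Put $U=\ker E$. Let $U'$ be the image of $\bigoplus_i(1+s_i)$ in the span of the $s_i^2$-cells. There are orthogonal decompositions, with $C$-bounded projections,
$$C_1=U\oplus C_1(X),\qquad C_2=\im A\oplus U'\oplus C_2(X).$$
The map $\partial$ restricts to an isomorphism $U'\to U$, which is multiplication by two. The map $E\partial$ vanishes on $\im A\oplus U'$, and on $C_2(X)$ it is a fixed nonzero multiple of the boundary map $\partial_X$ of $X$.

Let $\Theta$ be the identity on $U'$, and $1-(\partial|_{U'})^{-1}(1-E)\partial$ on the other two summands. Both $\Theta$ and $\Theta^{-1}$ are $C$-bounded, and $\Theta^*A\Theta=A$ because $AU'=0$. Replace $S$ by $\Theta S$, and apply $\Theta^*$ to the second component of $B$. Up to fixed scalars, $B$ becomes the direct sum of the identity of $\im A$, the isomorphisms $U'\to U$ and $U\to U'$, and the maps $\partial_X$ and $\partial_X^*$. The remaining block $j+\theta$ is invertible on $\R^\Omega$, with $1$-bounded inverse.

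The cokernel of the presentation has dimension $b_1(M)+|\Omega|-1$. The cokernels of $\partial_X$ and $\partial_X^*$ have dimensions $b_1(X)+|\Omega|-1$ and $b_2(X)$. Hence $b_1(M)=b_1(X)+b_2(X)$.

Triangulate a fixed rescaling of $N$ as in Proposition \ref{prop:derham}, and let $T$ be the lifted triangulation of $M$. Collapsing a maximal tree in $N$ is a chain equivalence over $\Z G$, and it gives a second finite presentation of $\cA(N)$. Since free modules are projective, two presentations of one module are related by matrices over $\Z G$ satisfying the hypotheses of Lemma \ref{lem:compare}. These matrices do not depend on $\Omega$. Using \eqref{eq:dual}, we conclude that
$$F_p(T)\approx F_p(X)+F_{p'}(X).$$
The claim about $\lambda^*$ now follows from Proposition \ref{prop:derham}.

\emph{Step 3: stable commutator length.} A rationally nullhomologous closed geodesic $\gamma$ in $M$ is homotopic to an edge loop of length $a\leq C\ell(\gamma)$. This loop has a filling of $\ell^1$ norm at most $F_1(T)a$. Let $\varphi$ be a homogeneous quasimorphism on $\pi_1M$ of defect one. A spanning tree assigns a group element to each oriented edge, so $\varphi$ defines a 1-cochain. Its coboundary is bounded by one, and its value on the loop is within $a$ of $\varphi(\gamma)$. So $|\varphi(\gamma)|\leq(1+F_1(T))a$. Bavard duality \cite[Section 2.5]{Cal} gives $\scl(\gamma)\leq C(1+F_1(T))\ell(\gamma)$.
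\end{proof}

\begin{thm}[cf.\ Theorem \ref{intro:sharp}]\label{thm:sharp}
For every sufficiently large power of two $n$, the manifold $N$ has a finite cover $M_n$ with
$$b_1(M_n)=0,\qquad\rho(M_n)\geq\frac1{n\log^Cn},\qquad\lambda^*(M_n)\leq2^{-n/2}.$$
Consequently, Theorem \ref{intro:sharp} holds.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:degree}, with $\Delta=C\log n$, to the complex of Proposition \ref{prop:complex}, and then apply Proposition \ref{prop:realize}. For the upper bound in Theorem \ref{intro:sharp}, take the largest such $n$ with $n\log^Cn\leq1/t$. The lower bound is Theorem \ref{thm:main}.
\end{proof}

\begin{prop}\label{prop:betti}
The manifold $N$ has a sequence of finite covers with $b_1>0$, $\rho\geq c$ and $\lambda^*\to0$.
\end{prop}

\begin{proof}
Take the rooted 4-ary tree of depth $n$, and add a loop $a_v$ at each vertex $v$. For each $v$ that is not a leaf, attach a 2-cell with boundary $2a_v-\sum_wa_w$, where $w$ runs over the children of $v$. This gives a complex $X$ of bounded complexity. For every 2-chain $S$, the triangle inequality gives
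$$\norm{\partial S}_1\geq(4-2)\norm S_1,\qquad\norm{\partial S}_\infty\geq(2-1)\norm S_\infty.$$
So $b_2(X)=0$, $b_1(X)=4^n$, and $F_1(X),F_\infty(X)\leq1$. For $S(v)=2^{-\operatorname{depth}(v)}$ we have $\norm S_2^2=n$, while $\partial S$ is supported at the root and the leaves and has $\norm{\partial S}_2^2=8$. Hence $F_2(X)\geq\sqrt{n/8}$. Now apply Lemma \ref{lem:degree} and Proposition \ref{prop:realize}.
\end{proof}

\end{document}
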